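\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Regulators and root discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Remak--Silverman inequality between the regulator and the discriminant of a number field in a form that is uniform in the degree. It follows that, in a family of totally real fields, the regulator grows at most exponentially with the degree if and only if the root discriminant is bounded. We also improve the upper bound for the class number of a real cyclotomic field.
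\end{abstract}

\maketitle

\section{Introduction}

This paper is about how small the regulator of a number field of large degree can be in terms of its discriminant, and about the resulting bounds for class numbers. The statements require a few definitions, which come first. Our conventions for constants and lattices are in section \ref{conventions}.

\subsection{Notation}\label{notation}

For a number field $k$, let $D_k$ be the absolute value of the discriminant, $h_k$ the class number, $\Reg(k)$ the regulator and $r(k)$ the rank of $\cO_k^\times$. Let
$$
\ell(k)=\frac{\log D_k}{[k:\Q]}
$$
be the logarithm of the root discriminant. Minkowski's bound gives $\ell(k)\ge\log(\pi/2)>2/5$ if $k\ne\Q$.

Throughout, $K$ is a number field of degree $n\ge2$, with $\cO=\cO_K$ and $r=r(K)$. Let $\rho$ be the largest unit rank of a proper subfield of $K$. We call $K$ {\em primitive} if its only proper subfield is $\Q$. For $1\le i\le r$, put
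$$
\ell_i=\min\{\ell(k) \ : \ k\subset K,\ r(k)\ge i\}.
$$
Thus $2/5<\ell_1\le\dots\le\ell_r$, and $\ell_i=\ell(K)$ for $i>\rho$.

The Weil height of a unit $u$ is $\hgt(u)=\frac1{2n}\sum_\sigma\big|\log|\sigma u|\big|$, where $\sigma$ runs over the embeddings $K\to\C$.

\subsection{Statement of Results}
There are two classical kinds of lower bound for $\Reg(K)$. The first depends only on the signature: Zimmert \cite{zimmert} showed that $\Reg(K)$ grows at least exponentially with $n$. The second depends on the discriminant.

\begin{thm}[Remak \cite{remak}, Silverman \cite{silverman}]\label{classical}
There are positive numbers $a_n$ and $b_n$, depending only on $n$, such that if $D_K>b_n$, then
$$\Reg(K)\ge a_n\big(\log(D_K/b_n)\big)^{r-\rho}.$$
\end{thm}

The constants have been improved by Friedman \cite{friedman} and by Akhtari and Vaaler \cite{av}. For a primitive field, the best versions known to us give the lower bound
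\begin{equation}\label{old}
\Big(\frac{\ell(K)-\log n}{n}\Big)^{r}
\end{equation}
up to a factor exponential in $n$, provided that $D_K>n^n$. They do not improve on Zimmert's bound until $\log D_K$ has order $n^2$. This leaves open whether a large root discriminant by itself forces $\Reg(K)^{1/n}$ to be large. Our main result shows that it does for primitive fields, and it accounts for the subfields in general.

\begin{thm}\label{main}
There is an absolute constant $c>0$ such that, for every number field $K$,
$$
\Reg(K)\ \ge\ \prod_{i=1}^r(c\,\ell_i).
$$
In particular, after decreasing $c$, we have $\Reg(K)\ge c^{\,r}\,\ell(K)^{r-\rho}$. If $K$ is primitive, then $\Reg(K)\ge(c\,\ell(K))^r$.
\end{thm}

The same argument bounds the number of small units.

\begin{thm}\label{count}
There is an absolute constant $C$ such that, for every $K$ and every $t>0$,
$$
\#\{u\in\cO^\times \ : \ \hgt(u)\le t\}\ \le\ C^n\prod_{i=1}^r\max(1,t/\ell_i).
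$$
In particular, a primitive field has at most $C^n$ units of height at most $\ell(K)$.
\end{thm}

\begin{rems}
Compared with (\ref{old}), Theorem \ref{main} gains a factor $n^r$, up to an exponential, and it has no hypothesis on $D_K$. Assuming the $abc$ conjecture, the bound for primitive fields is best possible in every degree $n\ge4$, apart from the value of $c$ (see Remark \ref{sharp}). The theorems themselves are unconditional. We have not computed $c$ or $C$.
\end{rems}

For totally real fields, we can now say exactly when the regulator has the exponential order of growth of Zimmert's bound.

\begin{cor}\label{real}
Suppose that $K$ is totally real.
\begin{enumerate}
\item We have $\Reg(K)^{1/n}\ge c\sqrt{\ell(K)}$.
\item On any set of totally real fields, $\Reg(K)^{1/n}$ is bounded if and only if $D_K^{1/n}$ is bounded.
\item If $K$ is primitive, then $h_K\le C^n\sqrt{D_K}$.
\end{enumerate}
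\end{cor}
\begin{proof}
Here $r=n-1$ and $\rho\le n/2-1$. So $r-\rho\ge n/2$, and Theorem \ref{main} gives (1), and with it one implication in (2). By \cite{louboutin}, the residue of $\zeta_K$ at $1$ is at most $(e\log D_K/(2n-2))^{n-1}$. The class number formula then gives
$$h_K\Reg(K)\le(e\,\ell(K))^{n-1}\sqrt{D_K}.$$
This proves the other implication in (2). Dividing by $\Reg(K)\ge(c\,\ell(K))^{n-1}$ proves (3).
\end{proof}

The field $\Q(\zeta_p)^+$ has root discriminant close to $2n$, so bounds of the type (\ref{old}) give nothing more than an exponential there. Theorem \ref{main} does better for every abelian field.

\begin{cor}\label{abelian}
If $K/\Q$ is abelian, then $\Reg(K)\ge(c\log n)^r$. For a prime $p\ge5$, the class number $h_p^+$ of $\Q(\zeta_p)^+$ satisfies
$$
h_p^+\le\Big(\frac{C\sqrt p}{\log p}\Big)^{(p-3)/2}.
$$
Hence the number of non-zero even eigenspaces of the $p$-class group of $\Q(\zeta_p)$ is at most
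$$
\frac p4-\frac{p\log\log p}{2\log p}+O\Big(\frac p{\log p}\Big).
$$
\end{cor}
\begin{proof}
We may assume $r\ge1$. There are at most $x^2$ primitive Dirichlet characters of conductor at most $x$. By the conductor-discriminant formula, an abelian field $k$ of degree $d\ge2$ therefore has $D_k\ge\sqrt{d!}$. Thus
$$\ell(k)\ge\max\big(\tfrac25,\tfrac12(\log d-1)\big)\ge\tfrac16\log d.$$
It follows that $\ell_i\ge\frac16\log(i+1)\ge\frac{i}{6r}\log(r+1)$, by concavity of the logarithm. Since $r!\ge(r/e)^r$ and $(r+1)^2\ge n$, the first statement follows from Theorem \ref{main}.

Now take $K=\Q(\zeta_p)^+$, so that $r=(p-3)/2$. Put $S_\chi=\sum_{a=1}^{p-1}\chi(a)\log|1-\zeta_p^a|$. Then $h_p^+\Reg(K)=\prod\frac12|S_\chi|$, the product being over the $r$ non-trivial even characters modulo $p$ \cite[Chapter 4]{washington}. By orthogonality,
$$\sum_\chi|S_\chi|^2\le(p-1)\sum_{a=1}^{p-1}\log^2|1-\zeta_p^a|=O(p^2).$$
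The inequality of the means gives $h_p^+\Reg(K)\le(Cp)^{r/2}$, and the bound on $h_p^+$ follows. The number of non-zero even eigenspaces is at most $\log h_p^+/\log p$.
\end{proof}

\begin{rem}
With Zimmert's bound in place of Theorem \ref{main}, the same computation gives $p/4+O(p/\log p)$. So our gain is in the second term only. Vandiver's conjecture predicts that all of these eigenspaces vanish.
\end{rem}

\subsection{Outline of the proof}

We count the units whose logarithms lie in a cube of size $t$, and we estimate the growth of this count when $t$ is doubled. The growth is controlled by the {\em additive} structure of the set $B_t$ of integers whose conjugates all have absolute value at most $e^t$.

In section 2, we show that if $B_t$ lies in a few affine subspaces of small dimension, then the growth is slow. The reason is that the sizes of the conjugates of an element are determined by its position in a hyperplane arrangement, and a subspace of small dimension meets few regions of the arrangement.

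In section 3, we show that if $B_t$ spans a large subspace, then the field it generates has a small discriminant. The tool is the linear Kneser theorem of Hou, Leung and Xiang \cite{hlx}. Theorems of this type were applied to the successive minima of orders by Vemulapalli \cite{vemulapalli}. Our argument uses Hadamard's inequality, and for that reason it only works above a threshold $t=\tau$, which may be as large as $\log n$.

In section 4, we treat $t\le\tau$ and add up the estimates. Below the threshold $B_t$ may span $K$, as the roots of unity do in a cyclotomic field. We use instead a bound on the cardinality of $B_t$, together with the theorem of Gowers, Green, Manners and Tao \cite{ggmt} on sets of small doubling. The cardinality bound is proved in section 5, using the work of Regev and Stephens-Davidowitz \cite{rsd} and of Klartag and Lehec \cite{kl}. For bounds on $|B_t|$ in fixed degree, see \cite{fhm}.

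\subsection{Remarks on conventions}\label{conventions}
The letters $c$ and $C$ denote positive absolute constants, which may change from one occurrence to the next.

A lattice is a discrete subgroup of a Euclidean space. Its determinant is its covolume in its real span, and the zero lattice has determinant $1$. The quotient of a lattice by a saturated sublattice is identified with its orthogonal projection, so that determinants multiply in exact sequences.

We use two norms on $K\otimes\R$:
$$
|x|=\Big(\sum_\sigma|\sigma x|^2\Big)^{1/2},\qquad\|x\|=\max_\sigma|\sigma x|.
$$
For the first, $\cO$ is a lattice of determinant $\sqrt{D_K}$. For the second, $\|x\|\ge1$ for all non-zero $x\in\cO$, and the unit ball contains a Euclidean cube of side $2$ centred at $0$. By Vaaler's theorem \cite{vaaler}, such a cube meets every linear subspace of dimension $m$ in a set of volume at least $2^m$. So, by Minkowski's second theorem, the successive minima $\mu_1\le\dots\le\mu_m$ for $\|\cdot\|$ of a sublattice $L\subset\cO$ of rank $m$ satisfy
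\begin{equation}\label{mink}
\mu_1\ge1,\qquad\mu_1\cdots\mu_m\le\det L.
\end{equation}

\section{Units in affine subspaces}

The purpose of this section is to compare the numbers of units at two different scales. We give one estimate in terms of multiplicative rank, and one in terms of linear dimension.

\subsection{} For each infinite place $v$ of $K$, fix a corresponding embedding $\sigma_v$. For $u\in\cO^\times$, let $\lambda(u)=(\log|\sigma_vu|)_v\in\R^{r+1}$, and let $\Lambda=\lambda(\cO^\times)$. For $t\ge0$, put
$$
B_t=\{x\in\cO \ : \ \|x\|\le e^t\},\qquad N(t)=\#\{y\in\Lambda \ : \ |y|_\infty\le t\}.
$$
Each point counted by $N(t)$ is the image of a unit in $B_t$.

\begin{lem}\label{packing}
\begin{enumerate}
\item An affine subspace of $K$ of dimension $m$ contains at most $(5e^t)^m$ points of $B_t$. In particular, $N(t)\le|B_t|\le(5e^t)^n$.
\item If $0<s\le t$ and $B_t$ lies in a subfield $k$, then $N(t)\le(5t/s)^{r(k)}N(s)$.
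\end{enumerate}
\end{lem}
\begin{proof}
Let $R\ge\delta>0$. In a normed space of dimension $m$, a set of diameter at most $2R$ with mutual distances at least $\delta$ has at most $(5R/\delta)^m$ points. Indeed, the open balls of radius $\delta/2$ around its points are disjoint and lie in a ball of radius $2R+\delta/2$. Taking $R=e^t$ and $\delta=1$ gives (1).

In (2), the points counted by $N(t)$ lie in a subspace of dimension $r(k)$. A maximal subset of them with mutual distances at least $s$ has at most $(5t/s)^{r(k)}$ elements. Every point is within distance $s$ of one of these, and each of these has $N(s)$ points of $\Lambda$ within distance $s$.
\end{proof}

\subsection{} The second estimate does not involve the rank of the group that the units generate.

\begin{prop}\label{cells}
Let $t\ge2$, and let $k\subset K$ be a subfield of degree $d$. Suppose that $B_t$ is contained in a union of $M$ affine $\Q$-subspaces of $k$, each of dimension at most $m$. Then
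$$
N(t)\le M\,e^{8\sqrt{md}}\,N(t/2).
$$
\end{prop}
\begin{proof}
For each infinite place $v$ of $k$, choose an embedding $\sigma_v$ of $k$. Consider the affine functions
$$
\pm\re\sigma_vx-e^{jt/4},\qquad\pm\im\sigma_vx-e^{jt/4}\qquad(-4\le j\le4)
$$
on $k\otimes\R$. There are at most $36d$ of them. Define the {\em type} of $x$ to be the set of those that are positive at $x$.

We first count the types that occur in the intersection of $B_t$ with an affine subspace of dimension $a$, where $1\le a\le\min(m,d)$. Since $B_t$ is finite, we may lower all of the functions by a small constant so that no type changes and none of them vanishes at a point of $B_t$. Different types then lie in different regions of an arrangement of at most $36d$ hyperplanes in $\R^a$. The number of regions is at most
$$
\sum_{i=0}^a\binom{36d}i\le\Big(\frac{100d}a\Big)^a\le e^{8\sqrt{ad}},
$$
because $x\log(100/x)\le8\sqrt x$ for $x>0$. If $a=0$, there is at most one type. So at most $Me^{8\sqrt{md}}$ types occur in $B_t$.

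Next, put $g_v(x)=\log\max(|\re\sigma_vx|,|\im\sigma_vx|)$. For $x\ne0$ we have
$$0\le\log|\sigma_vx|-g_v(x)\le\tfrac12\log2\le t/4.$$
If $u$ is a unit with $|\lambda(u)|_\infty\le t$, then $g_v(u)\in[-5t/4,t]$, and the type of $u$ determines for each $j$ whether $g_v(u)>jt/4$. Two such units $u,u'$ of the same type therefore have $|g_v(u)-g_v(u')|\le t/4$ for all $v$. Both lie in $k$, so $|\lambda(u)-\lambda(u')|_\infty\le t/2$. Hence each type accounts for at most $N(t/2)$ of the points counted by $N(t)$.
\end{proof}

\section{Relation to discriminants}

In this section, we bound the dimension of the span of $B_t$ in terms of the discriminant of the field $\Q(B_t)$. This will allow us to apply Proposition \ref{cells} with $M=1$.

\subsection{} For $\Q$-subspaces $U,V\subset K$, let $UV$ be the span of the products $uv$. The stabilizer $\{x\in K:xU\subset U\}$ of a non-zero subspace $U$ is a subfield of $K$.

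\begin{thm}[Hou--Leung--Xiang \cite{hlx}]\label{kneser}
Let $U,V\subset K$ be non-zero $\Q$-subspaces, and let $F$ be the stabilizer of $UV$. Then $\dim UV\ge\dim U+\dim V-[F:\Q]$.
\end{thm}

\begin{lem}\label{span}
Let $t\ge0$. Let $m$ be the dimension of the $\Q$-span of $B_t$, let $k=\Q(B_t)$, and let $d=[k:\Q]$. Then there is a positive integer $J\le3d/m$ such that $k$ is spanned by $k\cap B_{Jt}$.
\end{lem}
\begin{proof}
Let $V$ be the span of $B_t$, which contains $1$, and let $J=\lceil2d/m\rceil$. It is enough to show that $V^J=k$. Let $F\subset k$ be the stabilizer of $V^J$, and put $U=FV$. Then $U^J=V^J$. For $1\le j\le J$, the stabilizer of $U^j$ contains $F$ and stabilizes $U^J$, so it equals $F$. Repeated use of Theorem \ref{kneser} gives
$$
d\ge\dim U^J\ge J\big(\dim U-[F:\Q]\big)+[F:\Q].
$$
If $U\ne F$, then $\dim U\ge2[F:\Q]$, and the right side is greater than $Jm/2\ge d$. So $U=F$. Then $V\subset F$, which forces $F=k$ and $V^J=U^J=k$.
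\end{proof}

In the opposite direction, a field of small discriminant is spanned by small integers. The argument is that of \cite{bstttz}.

\begin{lem}\label{basis}
Every subfield $k\subset K$ is spanned by $k\cap B_{\ell(k)}$.
\end{lem}
\begin{proof}
Let $d=[k:\Q]$. Choose $x_1,\dots,x_d\in\cO_k$ so that $\|x_i\|$ is minimal among integers outside the span of $x_1,\dots,x_{i-1}$. The numbers $\mu_i=\|x_i\|$ are the successive minima of $\cO_k$. Let $\phi:k\to\Q$ be a non-zero linear form that kills $x_1,\dots,x_{d-1}$. The pairing $\phi(xy)$ is non-degenerate, so there is a permutation $\pi$ with $\phi(x_ix_{\pi(i)})\ne0$ for all $i$. Hence $\mu_i\mu_{\pi(i)}\ge\|x_ix_{\pi(i)}\|\ge\mu_d$. Multiplying over $i$ and applying (\ref{mink}) to the field $k$, we get $\mu_d^d\le D_k$.
\end{proof}

\subsection{} We define the threshold
\begin{equation}\label{tau}
\tau=\min_{k\subset K}\ \max\big(2,\ \ell(k),\ \log[K:k]\big),
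\end{equation}
where $k$ runs over all subfields of $K$.

\begin{prop}\label{dimension}
Let $t\ge\tau$, and let $m$, $k$ and $d$ be as in Lemma \ref{span}. Then $m\,\ell(k)\le12\,d\,t$.
\end{prop}
\begin{proof}
Let $F$ be a subfield attaining the minimum in (\ref{tau}). Since $\ell(F)\le t$, Lemma \ref{basis} shows that $F\subset k$. Put $f=[k:F]$, so that $\log f\le t$. By Lemma \ref{span}, there is an $F$-basis of $k$ contained in $B_{Jt}$. Its discriminant is a non-zero element of the relative discriminant ideal of $k/F$. By Hadamard's inequality, each conjugate of this element has absolute value at most $(fe^{2Jt})^f$. Therefore $D_k\le D_F^f(fe^{2Jt})^d$, and
$$
\ell(k)\le\ell(F)+\log f+2Jt\le4Jt\le12dt/m. \qedhere
$$
\end{proof}

\section{Counting units}

In this section, we prove Theorems \ref{main} and \ref{count}. The scales below $\tau$ and above $\tau$ are treated separately.

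\subsection{} For the scales below $\tau$ we need two inputs. The first is the following lemma, whose proof is postponed to section 5.

\begin{lem}\label{integers}
For all $t\ge1$, we have $\log|B_t|\le Cn(1+t^2/\tau)$.
\end{lem}

The second is the weak polynomial Freiman--Ruzsa theorem over $\Z$.

\begin{thm}[Gowers--Green--Manners--Tao \cite{ggmt}]\label{pfr}
There is an absolute constant $C$ with the following property. If $A\subset\Z^n$ is finite and non-empty and $|A+A|\le e^\delta|A|$, then there is a subset $A'\subset A$ with $|A'|\ge e^{-C\delta}|A|$ whose affine span has dimension at most $C\delta$.
\end{thm}

\begin{prop}\label{below}
We have $N(\tau)\le C^n$.
\end{prop}
\begin{proof}
Let $2\le t\le\tau$, and put $\varepsilon=1/t+t/\tau\le3/2$. Consider the ratios $|B_{s+\log2}|/|B_s|$ for $s=t+j\log2$ and $0\le j<\lfloor t\rfloor$. There are at least $t/2$ of them, and their product is at most $|B_{2t}|$. By Lemma \ref{integers}, one of them is at most $e^\delta$, with $\delta=C\varepsilon n$. For that $s$, the set $A=B_s$ contains $B_t$, and $|A+A|\le e^\delta|A|$ because $A+A\subset B_{s+\log2}$.

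Let $A'$ be given by Theorem \ref{pfr}, and let $U$ be the $\Q$-span of $A'-A'$. If $A$ meets $M$ cosets of $U$, then $M|A'|\le|A+A'|\le e^\delta|A|$. So both $\log M$ and $\dim U$ are at most $C\varepsilon n$. Proposition \ref{cells}, with $k=K$, gives
$$
\log\frac{N(t)}{N(t/2)}\le Cn\sqrt\varepsilon\le Cn\big(t^{-1/2}+(t/\tau)^{1/2}\big).
$$
Sum this over those $t=\tau,\tau/2,\tau/4,\dots$ that are at least $2$. Both series are geometric with bounded sum, so $N(\tau)\le C^nN(2)$. Finally, $N(2)\le(5e^2)^n$ by Lemma \ref{packing}.
\end{proof}

\subsection{} We can now bound $N(t)$ at every scale.

\begin{prop}\label{all}
For all $t>0$, we have $N(t)\le C^n\prod_{i=1}^r\max(1,t/\ell_i)$.
\end{prop}
\begin{proof}
For $t\le\tau$ this follows from Proposition \ref{below}. Put $t_j=2^j\tau$. Doubling $t$ multiplies the right side by at most $2^r$, so we may assume that $t=t_q$ for some $q\ge1$. For $1\le j\le q$, let
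$$
k_j=\Q(B_{t_j}),\qquad\Delta_j=\log\frac{N(t_j)}{N(t_{j-1})}.
$$
The fields $k_j$ form an increasing chain. Fix a field $k$ in this chain, of degree $d$. The indices $j$ with $k_j=k$ form an interval, which we divide into two parts.

First take those with $t_j\le2\ell(k)$. By Proposition \ref{dimension}, the span of $B_{t_j}$ has dimension at most $12dt_j/\ell(k)$. Proposition \ref{cells} gives
$$
\Delta_j\le8d\sqrt{12t_j/\ell(k)}.
$$
These bounds form a geometric progression, and their sum is at most $Cd$.

The remaining indices, if there are any, form an interval $a<j\le b$ with $t_a>\ell(k)$. By Lemma \ref{packing} (2),
$$
\sum_{a<j\le b}\Delta_j\le r(k)\log5+r(k)\log(t_b/t_a).
$$
Let $\nu(s)$ be the number of $i$ with $\ell_i\le s$. By the definition of the $\ell_i$, we have $\nu(s)\ge r(k)$ for $s\ge\ell(k)$. So the last term is at most $\int_{t_a}^{t_b}\nu(s)\,ds/s$.

We now sum over the distinct fields in the chain. Their degrees at least double from one to the next, so the degrees add up to at most $2n$. The intervals $(t_a,t_b)$ belonging to different fields are disjoint. Hence
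$$
\log\frac{N(t)}{N(\tau)}\le Cn+\int_0^t\nu(s)\frac{ds}s=Cn+\sum_{i=1}^r\log\max(1,t/\ell_i),
$$
and Proposition \ref{below} finishes the proof.
\end{proof}

\subsection{} The two theorems of the introduction follow from Proposition \ref{all}.

\begin{proof}[Proof of Theorem \ref{main}]
If $r=0$, both sides are $1$, so assume $r\ge1$. Let $n_v\in\{1,2\}$ be the local degree at $v$, and let $\Lambda'=\{(n_vy_v)_v:y\in\Lambda\}$. This is a lattice of determinant $\sqrt{r+1}\Reg(K)$ in a hyperplane of $\R^{r+1}$. The cube $[-t,t]^{r+1}$ contains at most $N(t)$ points of $\Lambda'$. By Vaaler's theorem, it meets the hyperplane in a set of volume at least $(2t)^r$. Letting $t\to\infty$, we obtain
$$
\frac{2^r}{\sqrt{r+1}\Reg(K)}\le\liminf_{t\to\infty}\frac{N(t)}{t^r}\le\frac{C^n}{\ell_1\cdots\ell_r}.
$$
Since $2^r\ge\sqrt{r+1}$ and $n\le2r+2\le4r$, this is the first statement. The others follow because $\ell_i>2/5$ for all $i$ and $\ell_i=\ell(K)$ for $i>\rho$.
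\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
If $\hgt(u)\le t$, then $\sum_v|\lambda(u)_v|\le2nt$. So $\lambda(u)$ lies in a cube $ta+[0,t)^{r+1}$, where $a\in\Z^{r+1}$ and $\sum_v|a_v|\le3n$. There are at most $2^n\binom{4n}n\le32^n$ such cubes, and each contains at most $N(t)$ points of $\Lambda$. The kernel of $\lambda$ lies in $B_0$, so it has order at most $5^n$. Now apply Proposition \ref{all}.
\end{proof}

\begin{rem}\label{sharp}
Assume the $abc$ conjecture, and fix $n\ge4$. We show that there are infinitely many primitive totally real fields of degree $n$ with $\Reg(K)\le(2\ell(K))^r$.

Choose distinct integers $a_1,\dots,a_n$ such that $g=\prod(x-a_i)$ has $n-1$ distinct critical values, and let $K$ be generated by a root $\theta$ of $f_T=\prod(x-a_iT)-1$. The cover $g$ has monodromy group $S_n$ and is unramified over $0$, so $f_T$ has Galois group $S_n$ over $\Q(T)$. By Hilbert's theorem, $K$ is primitive of degree $n$ for infinitely many positive integers $T$. For large $T$, the roots of $f_T$ are real and close to the $a_jT$. The logarithmic vector of the unit $\theta-a_iT$ has $i$-th entry $-(n-1)\log T+O(1)$, and its other entries are $\log T+O(1)$. Hence
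$$\Reg(K)\le(1+o(1))\,n^{n-2}(\log T)^{n-1}.$$

The discriminant of $f_T$ is $\pm n^n\prod_\gamma(\gamma T^n-1)$, where $\gamma$ runs over the critical values of $g$. This is a separable polynomial in $T$ of degree $n(n-1)$. Under $abc$, its value has radical at least $T^{n(n-1)-1-o(1)}$ (see \cite{granville}). The primes dividing it exactly once then have product at least $T^{n(n-1)-2-o(1)}$, and they all divide $D_K$. So $\ell(K)\ge\frac n2\log T$ for large $T$, and the claim follows.
\end{rem}

\section{Stable lattices and small integers}

It remains to prove Lemma \ref{integers}. We split $\cO$ into a dense sublattice and a sparse quotient. The quotient has few short vectors by a general fact about lattices, and the ring structure of $\cO$ forces the dense part to have small rank.

\subsection{} A lattice is {\em stable} if it has determinant $1$ and all of its sublattices have determinant at least $1$.

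\begin{thm}[Regev--Stephens-Davidowitz \cite{rsd}, Klartag--Lehec \cite{kl}]\label{covering}
There is an absolute constant $C_0$ such that every stable lattice of rank $m$ has covering radius at most $C_0\sqrt m$.
\end{thm}

In \cite[section 6]{rsd}, this is proved with $C_0$ replaced by a constant multiple of the largest isotropic constant of a symmetric convex body of dimension at most $m$. The main theorem of \cite{kl} is that isotropic constants are bounded.

The following consequence uses the reduction to stable lattices from \cite{rsd}.

\begin{lem}\label{sparse}
Let $L$ be a lattice of rank at most $n$, all of whose sublattices have determinant at least $1$. Then $L$ has at most $C^n$ points of length at most $\sqrt n$.
\end{lem}
\begin{proof}
We may assume $L\ne0$. Let $0=L^0\subset\dots\subset L^q=L$ be the canonical filtration \cite[section 2]{rsd}. Each $L^i/L^{i-1}$ is $\alpha_i$ times a stable lattice, with $\alpha_1<\dots<\alpha_q$. The hypothesis gives $\alpha_1\ge1$.

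Apply the linear map that is multiplication by $\alpha_i^{-1}$ on the orthogonal complement of $\R L^{i-1}$ in $\R L^i$. This map is injective and does not increase lengths. The image of $L$ has a filtration with stable quotients, and so it is stable: the determinant of a sublattice is at least the product of the determinants of the sublattices that it induces in those quotients. We may therefore assume that $L$ is stable.

The Voronoi cells of $L$ have volume $1$. By Theorem \ref{covering}, the cells of the points in question lie in the ball of radius $R=(1+C_0)\sqrt n$. Since $\int e^{-\pi|x|^2}dx=1$, this ball has volume at most $e^{\pi R^2}\le C^n$.
\end{proof}

\subsection{} For $s\in\R$, choose a sublattice $L_s\subset\cO$ that maximizes $s\rk L-\log\det L$, and has the largest rank among those that do. It exists because only finitely many sublattices have determinant below a given bound, and it is saturated. Let $w(s)=\rk L_s$.

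\begin{lem}\label{slopes}
\begin{enumerate}
\item Every sublattice of $\cO/L_s$ of rank $j>0$ has determinant greater than $e^{sj}$.
\item Let $\phi$ be a homomorphism from $L_s$ to a lattice, with image of rank $j$ and operator norm at most $e^t$. Then $\det\phi(L_s)\le e^{(s+t)j}$.
\item If $x\in B_t$, then $xL_s\subset L_{s+t}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), compare $L_s$ with the preimage in $\cO$ of the given sublattice. For (2), comparing $L_s$ with $\ker\phi$ gives $\det(L_s/\ker\phi)\le e^{sj}$. The induced map on $L_s/\ker\phi$ multiplies $j$-dimensional volumes by at most $e^{tj}$.

For (3), multiplication by $x$ followed by projection is a map $L_s\to\cO/L_{s+t}$ of operator norm at most $e^t$. By (1) and (2), its image is zero.
\end{proof}

The next result takes the place of Proposition \ref{dimension} below the threshold. It avoids Hadamard's inequality by comparing determinants directly.

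\begin{prop}\label{rank}
For $t\ge1$, we have $w(t)\le32\,nt/\tau$.
\end{prop}
\begin{proof}
Put $w=w(t)$, and assume $w>0$. Lemma \ref{slopes} (2), applied to the identity map, gives $\det L_t\le e^{tw}$. By (\ref{mink}), the first minimum of $L_t$ is at most $e^t$, and at least $w/2$ of its successive minima are at most $e^{2t}$. So there is a non-zero $y\in L_t\cap B_t$, and $B_{2t}$ spans a subspace of dimension at least $w/2$.

Let $k=\Q(B_{2t})$, $d=[k:\Q]$ and $f=[K:k]$. Then $f\le2n/w$. By Lemma \ref{span}, $k$ is spanned by elements of $B_{2Jt}$, for some $J\le6n/w$. Put
$$s=(2J+1)t\le13nt/w.$$
Lemma \ref{slopes} (3) shows that $ky\subset\Q L_s$.

Let $x=\Nm_{K/k}(y)/y$. This is a product of $f-1$ conjugates of $y$, so $x\in B_{ft}$. Define
$$
\phi:L_s\to\cO_k,\qquad\phi(z)=\Tr_{K/k}(xz).
$$
For $a\in k$ we have $\Tr_{K/k}(xay)=fa\Nm_{K/k}(y)$, so the image of $\phi$ has rank $d$. Give $\cO_k$ the Euclidean norm defined by the $d$ embeddings of $k$. By the Cauchy--Schwarz inequality, $\Tr_{K/k}$ has operator norm at most $\sqrt f$, and so $\phi$ has operator norm at most $\sqrt f\,e^{ft}$. Lemma \ref{slopes} (2) now gives
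$$
\sqrt{D_k}\le\det\phi(L_s)\le\big(\sqrt f\,e^{ft+s}\big)^d.
$$
Therefore
$$
\ell(k)\le\log f+2ft+2s\le(2+4+26)\frac{nt}w.
$$
The numbers $2$ and $\log f$ are also at most $32nt/w$. By the definition (\ref{tau}), we conclude that $\tau\le32nt/w$.
\end{proof}

\subsection{} We combine the estimates for the sublattice and the quotient.

\begin{proof}[Proof of Lemma \ref{integers}]
Every $x\in B_t$ has $|x|\le e^t\sqrt n$, and so does its image in $\cO/L_t$. By Lemma \ref{slopes} (1), we may apply Lemma \ref{sparse} to $e^{-t}(\cO/L_t)$. It shows that $B_t$ meets at most $C^n$ cosets of $L_t$. By Lemma \ref{packing} (1), each coset contains at most $(5e^t)^{w(t)}\le e^{3tw(t)}$ points of $B_t$. Proposition \ref{rank} then gives
$$
\log|B_t|\le Cn+96\,nt^2/\tau. \qedhere
$$
\end{proof}

\end{document}
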